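\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,mathtools,hyperref,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\Mb}{\overline M}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\dv}{\operatorname{div}}

\title{Baily--Borel compactifications for elliptic surfaces in mixed characteristic}
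\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the Baily--Borel compactification of the moduli space of elliptic surfaces with section as a projective scheme over $\Z[1/6]$, for every base genus and every height. When $p_g\ge2$ the period domain is not Hermitian symmetric, and the compactification was previously known to exist only by transcendental methods. Our construction is algebraic and uses theta functions. We also determine which families of stable elliptic surfaces are contracted to a point in it, in every characteristic other than $2$ and $3$. As an application, its ordinary locus is affine.
\end{abstract}

\maketitle

\section{Introduction}

There are two natural ways to compactify a moduli space of surfaces. The minimal model program adds stable surfaces at the boundary, while Hodge theory adds limits of periods. For curves, the resulting spaces are $\Mb_g$ and the Satake compactification. Both are defined over $\Z$, and the morphism between them remembers the components of positive genus of a normalized stable curve. The purpose of this paper is to establish the same picture for elliptic surfaces.

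The first kind of compactification is well understood. Following La Nave \cite{LN}, Ascher and Bejleri classified the log canonical models of elliptic surface pairs \cite{AB17}, and the corresponding moduli spaces are studied in \cite{AB19,AB21,Inc,BFH}. The basic object is the space of twisted stable maps to $\overline{\mathcal M}_{1,1}$ \cite{AV00,AV02}, which exists over $\Z[1/6]$.

The second kind was conjectured by Griffiths, proposed as a tool for studying stable surfaces in \cite{GGLR}, and constructed for all complex period maps by Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT} (see also \cite{HLS}). These constructions are transcendental. They say nothing about a given prime $p$, and they do not identify the surfaces that a boundary point remembers. Once $p_g\ge2$, there is no ambient Shimura variety from which to obtain this information.

Fix a genus $g\ge0$ and a height $n\ge1$. Let $\Mb_{g,n}^{\mathrm{ell}}$, or simply $\Mb$, be the normalized compactification by twisted stable maps, over $\Z[1/6]$, of the space of elliptic surfaces $X\to C$ with section, $g(C)=g$ and $\chi(\cO_X)=n$ (see Section \ref{sec:ell}). It carries $\Q$-line bundles $\lambda_1$ and $\lambda_2$ extending $\det H^0(\Omega^1_X)$ and $\det H^0(\Omega^2_X)$. Our first result is the following.

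\begin{theorem}\label{thm:main}
For all $c\gg0$, the class $\lambda_2+c\lambda_1$ is semiample on $\Mb$ over $\Z[1/6]$. Its ample model
$$\varphi:\Mb\to M^*$$
does not depend on $c$, and $M^*$ is normal, flat and projective over $\Z[1/6]$. Over $\CC$, the period map for $H^1$ and $H^2$ extends to a morphism from $\Mb_\CC$ to the Baily--Borel compactification of its image, and $\varphi_\CC$ is the Stein factorization of this morphism.
\end{theorem}

In positive characteristic even nefness requires proof, since Hodge bundles need not be semipositive there \cite{MB81}.

Next we describe $\varphi$. A point of $\Mb$ is a union of elliptic surfaces glued along stable or twisted fibers, and each component has a Weierstrass model. We call a component \emph{inessential} if its base is $\PP^1$ and either it has height $1$, or it has constant $j$-invariant, height $m\ge2$ and exactly $m+1$ additive fibers. All other components are \emph{essential}.

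\begin{theorem}\label{thm:fibers}
Let $T$ be a smooth projective curve over an algebraically closed field $k$ of characteristic different from $2$ and $3$. A morphism $T\to\Mb$ is contracted by $\varphi$ if and only if the corresponding surface over $\overline{k(T)}$ satisfies the following:
\begin{enumerate}[label=(\alph*)]
\item the Weierstrass model of every essential component is defined over $k$, and
\item the $j$-invariant of every stable gluing fiber lies in $k$.
\end{enumerate}
\end{theorem}

The fibers of $\varphi$ are connected, so this determines them. On smooth complex surfaces the statement overlaps with known infinitesimal Torelli theorems \cite{Sai,Klo,SB}. In particular, the isotrivial inessential surfaces are the extremal surfaces for which Kloosterman showed that infinitesimal Torelli fails. Ikeda's examples \cite{Ike} show that $H^1$ cannot be omitted.

Call a surface \emph{ordinary} if Frobenius is bijective on $H^1(\cO)$ and $H^2(\cO)$. A basic property of Shimura varieties now carries over.

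\begin{cor}\label{cor:ord}
For every prime $p\ge5$, the ordinary locus of $\Mb_{\mathbb F_p}$ is the preimage of an affine open subset of $M^*_{\mathbb F_p}$. In particular, every complete curve in the ordinary locus satisfies (a) and (b).
\end{cor}

To prove Theorem \ref{thm:main}, we mark several general fibers of the $j$-map. The fundamental line bundle then becomes a root of the marked divisor, and we are led to a statement about cyclic covers of curves.

\begin{theorem}\label{thm:roots}
Let $r\ge4$ be even, and let $S$ be a normal integral scheme, projective and flat over $\Z[1/r]$. Let $\pi:\cC\to S$ be a twisted curve of genus $g$ with smooth generic fiber, let $D$ be a sum of $rn>0$ disjoint sections in its smooth locus, and let $L$ be a line bundle with $L^r\cong\cO(D)$. Then
$$\det\pi_*(\omega_\pi\otimes L)\otimes(\det\pi_*\omega_\pi)^c$$
is semiample for $c\gg0$.
\end{theorem}

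For $g=0$ these line bundles were studied by Fedorchuk \cite{Fed} and Bolognesi--Giansiracusa \cite{BG}, and they are known to be semiample. The new difficulty in higher genus comes from loops in the dual graph. We produce sections by projecting a product of $r$ theta functions onto a line, using a theta group in the spirit of Mumford \cite{Mum} and Moret-Bailly \cite{MB85}. Their nonvanishing reduces to an edge coloring problem on the dual graph.

Marking general hyperplane sections of a stable map in order to produce semiample divisors is an idea used by Coskun, Harris and Starr \cite{CHS}. For elliptic K3 surfaces, morphisms from stable pair compactifications to the Baily--Borel compactification appear in \cite{AB23,ABE}. When $p_g=1$, integral models are available from the theory of Shimura varieties \cite{MP}.

Sections \ref{sec:curves} and \ref{sec:ell} contain preliminaries. We prove Theorem \ref{thm:roots} in Sections \ref{sec:theta} and \ref{sec:nonvan}, Theorem \ref{thm:main} in Section \ref{sec:BB}, and Theorem \ref{thm:fibers} in Section \ref{sec:contract}. In Section \ref{sec:genus0} we show that for $g=0$ and $n\ge3$, unlike in the K3 case, the boundary of $M^*_\CC$ contains divisors.

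We do not treat characteristics $2$ and $3$. For $g>0$ we do not make $c$ explicit, and we do not claim that $\lambda_2$ alone is semiample in positive characteristic.

\section{Twisted curves and their Jacobians}\label{sec:curves}

\subsection{Hodge bundles}
Our twisted curves $\pi:\cC\to S$ are proper, tame and balanced, with connected fibers and with stack structure only at nodes \cite{AV02}. We write $C$ for the coarse space, $U$ for the smooth locus, $\omega$ for the relative dualizing sheaf, and $\lambda_1=\det\pi_*\omega$.

\begin{definition}
A line bundle $N$ on $\cC$ is \textbf{positive} if it has nonnegative degree on every component of every geometric fiber, and total degree $n\ge1$.
\end{definition}

A nonzero section of $N^{-1}$ on a fiber would be nowhere zero on one component, hence on its neighbors, hence everywhere. This is impossible. By duality, $\pi_*(\omega\otimes N)$ is therefore locally free of rank $h=g-1+n$ and commutes with base change. We put
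$$\lambda(N)=\det\pi_*(\omega\otimes N)=\det R\pi_*N^{-1}.$$

Suppose now that the base is an algebraically closed field $k$, and let $C_v$ be the normalized components of $C$. A \emph{branch} is a point $y\in C_v$ lying over a node. Let $N_v$ be the dual of the pushforward to $C_v$ of $N^{-1}$ from the corresponding normalized component of $\cC$. The pullback of $N_v$ to that component is $N(\sum b_yy)$ for rational \emph{weights} $b_y\in[0,1)$. The branches $y,y'$ of a node either both have weight $0$, in which case we call the node \emph{free}, or satisfy $b_y+b_{y'}=1$. There is an exact sequence
\begin{equation}\label{eq:res}
0\to H^0(\cC,\omega\otimes N)\to\bigoplus_vH^0\Big(C_v,\omega_{C_v}\otimes N_v\big(\textstyle\sum_{y\text{ free}}y\big)\Big)\to\bigoplus_{\text{free nodes}}k,
\end{equation}
where the last map adds the residues at the two branches of a node.

\subsection{Change of model}
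Let $R$ be an excellent DVR with fraction field $K$ and uniformizer $t$. Fix a smooth projective curve $C_K$, a line bundle $N_K$ on it, and a nonzero section $F$ of $N_K^r$. Put $\mathfrak d=\frac1r\dv F$.

\begin{definition}
A \textbf{model} is a nodal curve $C/R$ extending $C_K$, together with a reflexive extension $\cO(N)$ of $N_K$ such that $F$ is a regular section of $\cO(rN)$. Its \textbf{lattice} is $H^0(C,\omega(N))$. The model is \textbf{adapted} if $F$ has no vertical zeros, the closure of $\mathfrak d$ lies in the smooth locus, and its restriction to the closed fiber has coefficients at most $1$.
\end{definition}

\begin{lemma}\label{lem:model}
The lattice $\EE'$ of an adapted model $(C',N')$ is contained in the lattice $\EE$ of any model $(C,N)$. In particular, any two adapted models have the same lattice. If $F$ vanishes along the whole closed fiber of $C$, then $\EE'\subset t\EE$.
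\end{lemma}

\begin{proof}
The pair $(C',C'_0+\mathfrak d)$ is log canonical. This is clear at the nodes, and elsewhere it is inversion of adjunction on a regular surface. If $\alpha\in\EE'$, then $\alpha^r/F$ is a section of $\omega^r(r\mathfrak d)$ on $C'$. Each component of $C_0$ is a divisor over $C'$ along which $t$ has order $1$. By log canonicity, $\alpha^r/F$ is a regular section of $\omega_{C/R}^r$ at the generic point of that component. Multiplying by $F$ gives both inclusions.
\end{proof}

\subsection{Jacobians}
Let $S$ be normal and integral, and let $C\to S$ be a nodal curve of genus $g$ with smooth generic fiber. Line bundles of multidegree zero form a semiabelian scheme $G\to S$ \cite[9.4]{BLR}. We use two standard facts.

\begin{enumerate}[label=(J\arabic*)]
\item There is a morphism $S\to A_g^*$ to the Satake compactification, which is projective over $\Z$, and a power of $\lambda_1$ is the pullback of an ample line bundle. The image of a geometric point $s$ is the moduli point of the abelian part of $G_s$. This is the principally polarized Jacobian of the normalization of $C_s$ \cite[V.2]{FC}.
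\item A line bundle on $G$ that is trivial on the generic fiber is pulled back from $S$. Indeed, it is represented by a vertical divisor, and $G\to S$ is smooth with connected fibers and has a section.
\end{enumerate}

Let $G$ be an extension of an abelian variety $A$ by a torus $\TT$, over an algebraically closed field in which $r$ is invertible. Every line bundle $\cD$ on $G$ descends to $A$. It therefore has a $\TT$-linearization, which is unique up to a character. The weight decomposition has the form $H^0(G,\cD)=\bigoplus_\mu H^0(A,\cD_\mu)$, where the $\cD_\mu$ are algebraically equivalent. The induced action $\rho$ of $\TT[r]$ on $\cD^r$ does not depend on the linearization.

\begin{lemma}\label{lem:lin}
Let $\gamma$ be an automorphism of $\cD^r$ of finite order that covers translation by $\tau\in G$. Then $\gamma$ commutes with $\TT$. If $\tau\in\TT[r]$, then $\gamma=\chi(\gamma)\rho_\tau$ for a root of unity $\chi(\gamma)$.
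\end{lemma}

\begin{proof}
Conjugation by $\gamma$ twists the linearization by a character. This character has finite order, so it is trivial. If $\tau\in\TT[r]$, then $\gamma\rho_\tau^{-1}$ is a $\TT$-invariant unit, hence a constant, and it has finite order.
\end{proof}

The same discussion applies to a semiabelian scheme of constant toric rank over a smooth curve, after an \'etale base change that splits the torus.

\begin{lemma}\label{lem:norm}
Let $f:S'\to S$ be a proper, surjective, generically finite morphism of normal integral noetherian schemes, and let $M$ be a line bundle on $S$. If a section of $f^*M$ does not vanish at $x'$, then some section of a positive power of $M$ does not vanish at $f(x')$.
\end{lemma}

\begin{proof}
The coefficients of the characteristic polynomial of the section are regular sections of powers of $M$. If they all vanished at $f(x')$, the section would vanish at $x'$.
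\end{proof}

\section{Preliminaries on elliptic surfaces}\label{sec:ell}

Let $\cK$ be the stack over $\Z[1/6]$ of unmarked twisted stable maps $\cC\to\overline{\mathcal M}_{1,1}$ of genus $g$ whose $j$-map has degree $12n$. It is proper, with finite diagonal and projective coarse space \cite[Theorem 1.4.1]{AV02}. Pulling back the universal curve gives a surface $f:\cX\to\cC$. Its fundamental line bundle $L=f_*\omega_f$ carries sections $c_4,c_6,\Delta$ of weights $4,6,12$, with $j=c_4^3/\Delta$ and $L^{12}=j^*\cO(1)$. In particular $L$ is positive. Since $\omega_{\cX}=f^*(\omega\otimes L)$, we set $\lambda_2=\lambda(L)$.

\begin{definition}
Let $\mathcal M^\circ\subset\cK_\Q$ be the open substack where $\cC$ and $\cX$ are smooth. We define $\Mb$ to be the coarse space of the normalization of the closure of $\mathcal M^\circ$ in $\cK$.
\end{definition}

Consider a geometric point of $\cK$. The fibers of $f$ over the nodes of $\cC$ are the \emph{gluing fibers}. Stabilizers act faithfully on $L$, so the gluing fiber is stable over a free node and twisted over any other node.

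On $C_v$, the triple $(L_v,c_4,c_6)$ defines the \emph{Weierstrass model} $X_v$ of the component, of height $n_v=\deg L_v$. We allow $j\equiv\infty$. Kodaira's formula reads
\begin{equation}\label{eq:kodaira}
L_v^{12}\cong\cO(12B_v)\otimes j^*\cO(1),\qquad B_v=\sum b_yy,
\end{equation}
where $12B_v$ is the common zero divisor of $c_4^3$ and $c_6^2$. The additive fibers of $X_v$ lie over the points of $B_v$, with the following weights.
$$
\begin{array}{c|ccccccc}
\text{fiber}&\mathrm{II}&\mathrm{III}&\mathrm{IV}&\mathrm I_m^*,\ \mathrm N_1&\mathrm{IV}^*&\mathrm{III}^*&\mathrm{II}^*\\ \hline
b_y&1/6&1/4&1/3&1/2&2/3&3/4&5/6
\end{array}
$$
For types $\mathrm{II}$, $\mathrm{III}$, $\mathrm{IV}$ and $\mathrm N_1$, the number $1-b_y$ is the wall $a_0$ of \cite[Theorem 1.1]{AB17}.

For a finite set $I$ of scalars we put
$$F_I=\prod_{i\in I}(c_4^3-i\Delta),\qquad r=12|I|.$$
This is a section of $L^r$ with zero scheme $\sum_i j^*(i)$. As a section of $L_v^r$, it vanishes in addition along $rB_v$.

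\section{Semiampleness I: theta groups}\label{sec:theta}

We begin the proof of Theorem \ref{thm:roots}. We may assume that $h=g-1+n\ge1$.

By (J1), it suffices to show that $\lambda(L)$ is semiample relative to $A_g^*$. Let $O$ be the strict henselization of $A_g^*$ at a closed point, and replace $S$ by a connected component of its base change to $O$. Now $S$ is normal, integral and proper over $O$. Its closed fiber $Z$ is connected, $\lambda_1$ is torsion, and the polarized abelian part $A$ of $G_s$ is the same for all closed points $s\in Z$.

\emph{We must show that for each closed point $x\in Z$, some positive power of $\lambda(L)$ has a section that does not vanish at $x$.} By Lemma \ref{lem:norm}, we are free to replace $S$ by a finite normal cover. Write $K$ for the function field of $S$, and put $a=\dim A$.

We may assume that $G_K[r]$ is constant. The quasi-finite \'etale group scheme $G[r]$ is then a disjoint union of open subsets of $S$. Its rank is constant along $Z$, so each of these open sets either misses $Z$ or contains $Z$. In the second case it is all of $S$. Hence
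$$\Gamma:=G(S)[r]\xrightarrow{\ \sim\ }G_s[r]\qquad\text{for every closed point }s\in Z.$$

\subsection{Determinants}
All products below are taken over $S$. Let $\cP$ be the Poincar\'e bundle on $G\times C$, rigidified along one of the sections in $D$. For $N$ positive of degree $n$, define a line bundle on $G$ by
$$\delta_N=\det\mathrm{pr}_{G*}(\omega\otimes N\otimes\cP).$$
Its restriction to the zero section is $\lambda(N)$. The determinant of evaluation at $h$ points is a section
$$\Xi_N\in H^0\big(G\times U^h,\ \delta_N^{-1}\otimes(\omega\otimes N\otimes\cP)^{\boxtimes h}\big).$$
It is not identically zero on $\{0\}\times U_s^h$ for any $s$.

Evaluation at $w=(w_1,\dots,w_h)$ factors through restriction to the divisor $\sum w_i$. So the zero scheme of $\Xi_N$ is the sum of the diagonals and the theta divisor of the family of degree $g-1$ line bundles $\omega\otimes N\otimes\xi(-\sum w_i)$, where $\xi\in G$.

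Put
$$\cD=\delta_L^{-1}\otimes\cP^{\boxtimes h}\ \text{ on }G\times C^h,\qquad \cF=\cD^r\otimes(\omega^r\otimes L^r)^{\boxtimes h}\ \text{ on }G\times U^h,$$
and let $\Psi=\Xi_L^r\in H^0(\cF)$. On the generic fiber, consider the surjection
$$\alpha:G_K\times C_K^h\to\Pic^{g-1}(C_K),\qquad(\xi,w)\mapsto\omega\otimes L\otimes\xi(-\textstyle\sum w_i),$$
and let $\Theta\subset\Pic^{g-1}(C_K)$ be the theta divisor. The space
$$W=\Psi\cdot\alpha^*H^0(\cO(r\Theta))\subset H^0(\cF_K)$$
has dimension $r^g$.

\subsection{The theta group}
Let $\tau\in\Gamma$. By the theorem of the square and (J2), the bundles $t_\tau^*\cD^r$ and $\cD^r$ are isomorphic locally on $S$. The automorphisms $\gamma$ of $\cD^r$ that cover $t_\tau$ thus form a $\mathbb G_m$-torsor over $S$, and those with $\gamma^{2r}=1$ form a $\mu_{2r}$-torsor. After a finite \'etale cover, all of these $\mu_{2r}$-torsors are trivial.

Commutators of such automorphisms are $r$th roots of unity. It follows that the $\gamma$ with $\gamma^{2r}=1$ form a finite group
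$$1\to\mu_{2r}\to\cH\to\Gamma\to1,$$
whose order is invertible in $O$. It acts on $H^0(\cF\otimes\cN)$ for every line bundle $\cN$ on $S$. It preserves $W$, on which it acts through the theta group of $\cO(r\Theta)$.

Let $w$ be a closed point of $C^h$ over $s\in Z$, and let $\TT$ be the toric part of $G_s$. Let $\Gamma_0\subset\Gamma$ correspond to $\TT[r]$, and let $\cH_0\subset\cH$ be its preimage. Apply Lemma \ref{lem:lin} to the line bundle $\cD_w$ on $G_s$. It shows that $\cH_0$ is central in $\cH$, and it gives a character $\chi$ of $\cH_0$.

\begin{lemma}\label{lem:chi}
The subgroup $\cH_0$ and the character $\chi$ do not depend on $w$.
\end{lemma}

\begin{proof}
Over a smooth connected curve mapping to $C^h\times_SZ$, the torus and the action $\rho$ exist in families, so $\Gamma_0$ and $\chi$ are constant. Any two closed points of the connected projective scheme $C^h\times_SZ$ are joined by a chain of such curves.
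\end{proof}

Let $e_\chi\in O[\cH]$ be the idempotent attached to $\chi$.

\begin{prop}\label{prop:project}
Let $\cN$ be a line bundle on $S$, and let $\Phi\in H^0(\cF\otimes\cN)$ be a section whose generic fiber lies in $W\otimes\cN_K$. If $e_\chi\Phi$ is nonzero on the fiber over $x$, then $\cN$ has a section that does not vanish at $x$.
\end{prop}

\begin{proof}
Let $s\in Z$ be a closed point. Choose $w\in U_s^h$ such that the restriction $\theta\in H^0(G_s,\cD_w)$ of $\Xi_L$ is nonzero. Let $\mu$ be a vertex of the convex hull of the weights of $\theta$. The component of $\theta^r$ of weight $r\mu$ is then
$$0\ne\theta_\mu^r\in H^0(A,\cD_{w,\mu}^r).$$

The line bundle $\cD_{w,\mu}$ defines the principal polarization of $A$. Indeed, the normalization sequence shows that $\cD_w$ differs from the pullback of a theta bundle on $A=\prod\mathrm{Jac}(C_v)$ by powers of the bundles $\cP|_{G_s\times\mathrm{point}}$, and these come from $\Pic^0(A)$.

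By Lemma \ref{lem:lin}, the group $\cH$ acts on $H^0(A,\cD_{w,\mu}^r)$ through the theta group of $\cD_{w,\mu}^r$. The subgroup $\cH_0$ acts by $\chi$, and $\cH/\cH_0=A[r]$. This representation is therefore irreducible of dimension $r^a$ \cite[\S1]{Mum}. The algebra $e_\chi O[\cH]$ has rank $r^{2a}$ and $O$ is henselian, so it is a matrix algebra. Fix matrix units $e_{il}$ in it.

Nonscalar elements of a theta group have trace zero. Hence $\dim e_\chi W=r^g/|\Gamma_0|=r^a$, and \emph{$e_{11}W$ is a line}. All the sections $e_{1l}\Psi$ and $e_{1i}\Phi$ are thus proportional over $K$. Since $G\times U^h\to S$ is flat, the ratio of two of them is regular at every point of $S$ over which the denominator is not identically zero.

The map $\Psi\mapsto\theta_\mu^r$, given by restriction and projection to a weight space, is $\cH$-equivariant. So some $e_{1l}\Psi$ is nonzero over $s$. We obtain a morphism
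$$[e_{1l}\Psi]_l:S\to\PP_O^{r^a-1}.$$
Its value at $s$ is the line spanned by $\theta_\mu^r$ in the irreducible representation above.

We claim that this morphism takes finitely many values on $Z$. The polarized abelian variety $A$ does not depend on $s$. Up to translation, $(\cD_{w,\mu},\theta_\mu)$ is a fixed line bundle on $A$ with its unique section. The theta group of the $r$th power of this bundle has finitely many elements of order dividing $2r$, so it receives finitely many homomorphisms from $\cH$. This proves the claim.

As $Z$ is connected, the morphism is constant on $Z$. Therefore a single section $e_{1l}\Psi$ is nonzero over every point of $Z$, and hence over every point of $S$. The ratios
$$e_{1i}\Phi\,/\,e_{1l}\Psi$$
are then global sections of $\cN$. Since $e_\chi=\sum_ie_{i1}e_{1i}$, they do not all vanish at $x$.
\end{proof}

\section{Semiampleness II: nonvanishing}\label{sec:nonvan}

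We keep the notation of Section \ref{sec:theta} and construct the sections $\Phi$. Choose a partition $D=E_1+\dots+E_r$ into divisors of degree $n$, and elements $\tau_1,\dots,\tau_r\in\Gamma_0$ with sum zero. The line bundles $N_k=\cO(E_k)\otimes\tau_k$ are positive, and $\bigotimes N_k\cong L^r$.

On $G_K$, the bundle $\delta_{N_k}$ is the translate of $\delta_L$ by $N_k\otimes L^{-1}$. By the theorem of the square and (J2),
$$\Phi=\prod_{k=1}^r\Xi_{N_k}\in H^0(\cF\otimes\cN),\qquad\text{where}\quad\cN=\lambda(L)^r\otimes\bigotimes_k\lambda(N_k)^{-1}.$$
Its divisor shows that its generic fiber lies in $W\otimes\cN_K$.

\begin{lemma}\label{lem:torsion}
Each $\lambda(N_k)$ is torsion.
\end{lemma}

\begin{proof}
Taking residues along $E_k$ gives $\lambda(\cO(E_k))\cong\lambda_1$, which is torsion. Put $\delta=\delta_{\cO(E_k)}$. By (J2) we have $t_{\tau_k}^*\delta^r\cong\delta^r\otimes Q$, where $Q=(\lambda(N_k)\otimes\lambda_1^{-1})^r$. Iterating this $r$ times shows that $Q^r$ is trivial.
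\end{proof}

By Proposition \ref{prop:project} and Lemma \ref{lem:torsion}, the next statement completes the proof of Theorem \ref{thm:roots}.

\begin{prop}
For each closed point $x\in Z$, there is a choice of the $E_k$ and $\tau_k$ such that $e_\chi\Phi$ is nonzero over $x$.
\end{prop}

\begin{proof}
\emph{Step 1: replacing $G$ by divisors.} Work \'etale locally near $x$. Choose a sum $P$ of $u$ disjoint sections of $U\setminus D$, of large degree on every component of $C_x$. Let $w$ be a general point of a component of $U_x^h$ on which $\Xi_L(0,\cdot)\ne0$, and let $\theta=\Xi_L(\cdot,w)$ as before.

Let $q$ range over the $u$-tuples of distinct points of $U_x$ that avoid $w$ and have the same multidegree as $P$. Since $P$ is large, the map
$$\beta:q\mapsto\cO(P-\textstyle\sum q_i)\in G_x$$
is smooth and surjective.

Let $\Xi'$ and $\Xi'_k$ be the evaluation determinants on $U^{h+u}$ of $\omega\otimes L(P)$ and $\omega\otimes N_k(P)$. We claim that, up to a nonzero constant,
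\begin{equation}\label{eq:ratio}
\frac\Phi\Psi(\beta(q),w)=\frac{\prod_k\Xi'_k(w,q)}{\Xi'(w,q)^r}.
\end{equation}
On the generic fiber, with $w$ and $q$ variable, the two sides have the same divisor. They therefore differ by an element of $K^\times$. Putting $q=P$ reduces $\Xi'$ and $\Xi'_k$ to $\Xi_L(0,\cdot)$ and $\Xi_{N_k}(0,\cdot)$, up to units and a common factor. So this element is a unit at $x$, and we may specialize.

\emph{Step 2: expansion over orientations.} Expansions of this kind go back to Beauville \cite{Bea} and Alexeev \cite{Ale}. Let $L_v$ and $b_y$ be as in \eqref{eq:res}, for $L$ on $\cC_x$. An \emph{orientation} $o$ of a set of nodes is a choice of one branch at each of them. Write $o_v$ for the sum of the chosen branches on $C_v$.

By \eqref{eq:res}, $\Xi'$ is, up to a nonzero constant, the determinant of a matrix whose rows are evaluations and residue conditions. Each residue row is a sum of two terms, one for each branch. Expanding by multilinearity gives
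$$\Xi'=\sum_o\Xi'_o,$$
where $o$ runs over orientations of the free nodes. The term $\Xi'_o$ is a nonzero constant times the product over $v$ of the evaluation determinants of $\omega_{C_v}\otimes L_v(P+o_v)$. It occurs exactly when all of these matrices are square. This means that for every $v$, the number of points of $w$ on $C_v$ is $g(C_v)-1+m_v$, where
$$m_v=\deg L_v+\deg o_v.$$

Since $\Xi'(w,P)\neq0$, some $o$ occurs. Fix it. At each free node, \emph{redefine} the weights by putting $b_y=1$ on the branch chosen by $o$ and $b_{y'}=0$ on the other. Now $b_y+b_{y'}=1$ at every node, each $rb_y$ is an integer, and
\begin{equation}\label{eq:mv}
L_v(o_v)^r\cong\cO_{C_v}\big(D+\textstyle\sum_yrb_yy\big),\qquad rm_v=|D\cap C_v|+\sum_{y\in C_v}rb_y.
\end{equation}

Represent $\tau_k$ by gluing constants $\tau_{k,e}\in\mu_r$ at the nodes $e$. Any system of constants with $\prod_k\tau_{k,e}=1$ for all $e$ is allowed, and we use only such systems. The same expansion gives
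$$\Xi'_k=\sum_{o'}\tau_k^{o'}\,\Xi'_{k,o'}.$$
Here $o'$ runs over the orientations of all the nodes with $|E_k\cap C_v|+\deg o'_v=m_v$ for every $v$. The factor $\tau_k^{o'}$ is the product of the $\tau_{k,e}$ over the nodes where $o'$ differs from a fixed reference orientation. The term $\Xi'_{k,o'}$ does not depend on $\tau_k$. It is a nonzero constant times the product of the evaluation determinants of the bundles $\omega_{C_v}(E_k+P+o'_v)$.

\emph{Step 3: weights of the terms.} For a tuple $\mathbf o=(o^1,\dots,o^r)$ of such orientations, put
$$f_{\mathbf o}(q)=\prod_k\Xi'_{k,o^k}(w,q)\Big/\Xi'_o(w,q)^r.$$
This is a rational function on a product of symmetric powers of the $C_v$. The diagonals cancel in its divisor. By \eqref{eq:mv}, what remains is the pullback of a divisor on $A$, plus $\sum_yc_y\{q\ni y\}$, where
$$c_y=rb_y-\#\{k:o^k\text{ chooses }y\}.$$
Note that $c_y+c_{y'}=0$ at every node.

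A general fiber over $A$ is a product of complete linear systems. At the point given by sections $(s_v)$, the function $f_{\mathbf o}$ is a constant times $\prod_{\{y,y'\}}(s(y)/s(y'))^{c_y}$. The ratios $s(y)/s(y')$ are the gluing constants of the line bundle $\cO(\sum q_i)$. Hence $f_{\mathbf o}$ descends along $\beta$ to a rational $\TT$-eigenfunction on $G_x$. It is invariant exactly when all $c_y$ vanish, and in that case we call $\mathbf o$ \emph{balanced}.

The same argument shows that ratios of terms of $\Xi'$ descend to $G_x$. So $\sigma=\theta\cdot\Xi'_o/\Xi'$ is a rational section of $\cD_w$. The divisor of $\Xi'(w,\cdot)$ is $\beta^*\dv\theta$, since both are the theta divisor of the same family of line bundles. Thus $\dv\sigma$ is pulled back from $A$, which makes $\sigma$ a $\TT$-eigenvector. Consequently $\cH_0$ acts on $\sigma^r$ by $\chi$.

By \eqref{eq:ratio}, up to a nonzero constant,
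\begin{equation}\label{eq:sum}
\Phi(\cdot,w)/\sigma^r=\sum_{\mathbf o}\Big(\prod_k\tau_k^{o^k}\Big)f_{\mathbf o}.
\end{equation}
It now suffices to make the $\TT$-invariant part of \eqref{eq:sum} nonzero. This part is the sum over balanced tuples.

\emph{Step 4: a balanced tuple exists.} Form a bipartite multigraph with the points of $D$ and the nodes on one side, and the components $v$ on the other. Join each point of $D$ to its component by one edge. For each branch $y\in C_v$ of a node $e$, join $e$ to $v$ by $rb_y$ edges labelled $y$. Every node has valence $r$, and by \eqref{eq:mv} the vertex $v$ has valence $rm_v$. Split $v$ into $m_v$ vertices of valence $r$.

By K\H onig's edge coloring theorem, we can color the edges with $r$ colors so that edges sharing a vertex have different colors. Let $E_k$ consist of the points of $D$ whose edge has color $k$. At each node, let $o^k$ choose the label of the edge of color $k$. Then $|E_k\cap C_v|+\deg o^k_v=m_v$, and summing over $v$ gives $\deg E_k=n$. Each branch $y$ is chosen $rb_y$ times, so the tuple is balanced.

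\emph{Step 5: avoiding cancellation.} Fix this partition. The coefficient $\prod_k\tau_k^{o^k}$ is a character of the group of allowed systems $(\tau_{k,e})$, with exponents in $\{0,1\}$. Since $r\ge3$, two tuples give the same character only if, at each node, their exponents differ by a number independent of $k$. For two balanced tuples the exponents at a node have the same sum, so this number is zero.

Distinct balanced tuples therefore give distinct characters. By linear independence of characters, the sum over balanced tuples is nonzero for some choice of the $\tau_k$.
\end{proof}

\section{The Baily--Borel compactification}\label{sec:BB}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $x$ be a closed point of $\Mb$. By \cite[Theorem 2.7]{EHKV}, the component containing $x$ has a finite cover by a normal integral scheme $S_1$ that carries a family $(\cC,L)$ of twisted stable maps. Let $K$ be an algebraic closure of its function field. Fix a point $\bar x$ over $x$ on the normalization of $S_1$ in $K$.

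Choose a set $I\subset K$ of algebraic integers with the following properties:
\begin{enumerate}[label=(\roman*)]
\item $|I|$ is a power of $2$, and $|I|\ge n$;
\item $I$ contains no branch value of the $j$-map of the generic curve;
\item the residues of $I$ at $\bar x$ are distinct, and they avoid the values of $j$ at the nodes of $C_{\bar x}$ and on the components where $j$ is constant.
\end{enumerate}
Then $r=12|I|$ is invertible in $\Z[1/6]$. On the generic curve, $D=\dv F_I$ consists of $rn$ distinct points, and $L^r\cong\cO(D)$.

The stack of stable pointed curves with an $r$th root of the marked divisor has a compactification by twisted curves that is proper over $\Z[1/r]$ \cite{ACV,Chi}. So there is a normal projective alteration $S\to S_1$, with function field in $K$, over which the generic triple $(C,D,L)$ extends to a triple $(\cC',D',L')$ as in Theorem \ref{thm:roots}. Choose $x'\in S$ lying over the same point as $\bar x$ in the normalization of $S_1$ in the function field of $S$.

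At every divisorial valuation of the function field of $S$ centered on $S$, the pair $(\cC',L')$ gives an adapted model for $F_I$, and $(\cC,L)$ gives a model. By Lemma \ref{lem:model} and normality, the generic identification extends to a morphism
$$\lambda(L')\to\lambda_2.$$
At such a valuation centered at $x'$, the second model is adapted as well. This follows from (iii), because the multiplicities of $F_I$ on the closed fiber are at most $12n\le r$. So the morphism is an isomorphism at $x'$.

The two families have the same class $\lambda_1$ up to torsion, by (J1). By Theorem \ref{thm:roots}, for $c\gg0$ some multiple of $\lambda_2+c\lambda_1$ has a section on $S$ that does not vanish at $x'$. By Lemma \ref{lem:norm}, the same holds on $\Mb$ at $x$.

Since $\lambda_1$ is semiample and $\Mb$ is noetherian, $\lambda_2+c_0\lambda_1$ is semiample for some $c_0$. For $c>c_0$, the ample model of $\lambda_2+c\lambda_1$ contracts exactly the curves $T$ with
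\begin{equation}\label{eq:contracted}
\lambda_1\cdot T=\lambda_2\cdot T=0.
\end{equation}
So it does not depend on $c$. It is normal and flat over $\Z[1/6]$ because $\Mb$ is.

Now work over $\CC$. We combine $H^1$ and $H^2$ into the weight two variation $V=H^2\oplus(H^1\otimes H^1)$ on $\mathcal M^\circ$, and let $Y$ be its period image. Choose an alteration $S\to\Mb_\CC$ that carries a family, such that $S$ is smooth, the boundary has normal crossings, and the local monodromy is unipotent. By \cite[Theorems 1.1 and 1.2]{BFMT}, the period map extends to a morphism $S\to Y^{\mathrm{BB}}$. Under it, an ample line bundle pulls back to a power of the canonical extension of the Griffiths bundle. In weight two, the Griffiths bundle is $(\det F^2V)^2$ up to torsion.

Restrict $\cX$ to a general curve in $S$. The fibers are slc \cite{AV00} and the general fiber is smooth. So the total space has canonical singularities, and this remains true after base change. Its relative dualizing sheaf therefore has the same direct image as that of a semistable model. It follows that $\lambda_2$ is the canonical extension of $\det H^{2,0}$. The same is well known for $\lambda_1$ and $\det H^{1,0}$. Hence the Griffiths bundle is $2(\lambda_2+2g\lambda_1)$.

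Both $\lambda_1$ and $\lambda_2$ are nef over $\CC$, and $\lambda_1=0$ if $g=0$. So $S\to Y^{\mathrm{BB}}$ contracts exactly the curves satisfying \eqref{eq:contracted}. By Zariski's main theorem it descends to $\Mb_\CC$, and it factors through a finite morphism $M^*_\CC\to Y^{\mathrm{BB}}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ord}]
We have $H^1(\cO_\cX)=H^1(\cO_\cC)$ and $H^2(\cO_\cX)=H^1(L^{-1})$. The determinants of Frobenius on these spaces are sections $\mathrm{Ha}_i$ of $\lambda_i^{p-1}$, and the ordinary locus is where $\mathrm{Ha}_2\mathrm{Ha}_1^c\ne0$. A power of this section descends to a section of an ample line bundle on the Stein factorization of $\varphi_{\mathbb F_p}$, where its nonvanishing locus is affine. The fibers of $\varphi$ are geometrically connected, so this Stein factorization maps to $M^*_{\mathbb F_p}$ by a finite homeomorphism. Such a map sends affine open sets to affine open sets. The last assertion follows from Theorem \ref{thm:fibers}, which we prove next.
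\end{proof}

\section{Contracted curves}\label{sec:contract}

Let $T$ be as in Theorem \ref{thm:fibers}. We replace it by finite covers without further comment.

\subsection{A degree formula}
Let $\pi:Y\to T$ be a nodal curve whose generic fiber is smooth and defined over $k$. By (J1), $\deg\lambda_1=0$ and the dual graphs of the fibers are trees. For a Weil divisor $N$ on $Y$, put
$$\nu(N)=\deg\det R\pi_*\cO(-N).$$

A node $z$ of a fiber has local equation $xy=t^{m_z}$. It divides its fiber into two parts, and we let $C_z$ be one of them. Then $C_z^2=-1/m_z$, and $C_z\cdot C_{z'}=0$ for $z\ne z'$. Put $\sigma_z=N\cdot C_z$, and write $\langle\sigma\rangle=\{\sigma\}(1-\{\sigma\})$, where $\{\sigma\}$ is the fractional part.

In Riemann--Roch, an $A_{m-1}$ point at which $N$ has class $i\in\Z/m$ contributes $-i(m-i)/2m$ \cite[\S9]{Reid}. This is a computation on the minimal resolution, valid in any characteristic. Since $C_z$ is Cartier away from $z$, we have $\sigma_z\equiv\pm i/m_z$ modulo $\Z$. Therefore
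\begin{equation}\label{eq:RR}
2\nu(N)=N\cdot(N+\omega)-\sum_zm_z\langle\sigma_z\rangle.
\end{equation}

Suppose that $N\equiv\sum_{i=1}^ma_ix_i$, where the $x_i$ are disjoint sections in the smooth locus, $0<a_i<1$, and $\sum a_i=d\in\Z$. The vector $(a_i)$ lies in the relative interior of the convex hull of the indicator vectors of the $d$-element subsets of $\{1,\dots,m\}$. So there is a random $d$-element subset $E$ that contains $i$ with probability $a_i$ and takes every value with positive probability.

Let $e_z$ be the number of $i\in E$ such that $x_i$ meets $C_z$. It has mean $\sigma_z$. The divisor
$$Z_E=\sum_{i\in E}x_i-\sum_ia_ix_i+\sum_zm_z(e_z-\sigma_z)C_z$$
is orthogonal to every fiber component. So $-Z_E^2\ge0$ is the N\'eron--Tate height of its class on the generic fiber.

\begin{lemma}\label{lem:variance}
In this situation,
$$2\nu(N)=\mathbf E[-Z_E^2]+\sum_zm_z\big(\mathrm{Var}(e_z)-\langle\sigma_z\rangle\big).$$
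Every term is nonnegative. The term indexed by $z$ vanishes if and only if $e_z$ takes values in a set of two consecutive integers.
\end{lemma}

\begin{proof}
Put $\psi_i=-x_i^2=\omega\cdot x_i$. Then $N\cdot(N+\omega)=\sum a_i(1-a_i)\psi_i$, while
$$\mathbf E[-Z_E^2]=\sum_i a_i(1-a_i)\psi_i-\sum_z m_z\mathrm{Var}(e_z).$$
Now apply \eqref{eq:RR}. For the last statements, note that $\mathrm{Var}(e_z)-\langle\sigma_z\rangle$ is the mean of $(e_z-\lfloor\sigma_z\rfloor)(e_z-\lfloor\sigma_z\rfloor-1)$.
\end{proof}

\subsection{One component}
Let $\cC\to T$ be a family of twisted stable maps. We may assume that the components and branches of the geometric generic fiber are defined over $k(T)$. Let $Y_v\to T$ be the coarse spaces of the components of the normalization of $\cC$. Each is a nodal curve with generic fiber $C_v$, and the branches extend to disjoint sections in its smooth locus.

Let $\cO(-N_v)$ be the pushforward of $L^{-1}$ to $Y_v$. Then $12N_v\sim12B_v+j^*\cO(1)$, as in \eqref{eq:kodaira}.

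We will use that $X_v$ is defined over $k$ as soon as $(C_v,j,B_v)$ is. Indeed, these data determine the divisors of the nonzero sections among $c_4$ and $c_6$. So a power of $L_v$, and hence $L_v$ itself, is defined over $k$. After rescaling, so is $(c_4,c_6)$.

\begin{prop}\label{prop:component}
Suppose that $C_v$ is defined over $k$ and $n_v\ge1$. Then $\nu(N_v)\ge0$, with equality if and only if $X_v$ is inessential or defined over $k$.
\end{prop}

\begin{proof}
As in Section \ref{sec:curves}, a nonzero section of $L^{-1}$ on a fiber of this component would trivialize $L$ there, forcing $n_v=0$. So $R^1\pi_*\cO(-N_v)$ is locally free, and $\nu(N_v)$ is the degree of its dual $\EE=\pi_*\omega(N_v)$. This bundle has rank $g(C_v)-1+n_v$.

\emph{Inessential components.} If $C_v=\PP^1$ and $n_v=1$, then $\EE=0$. In the other case, $\sum(1-b_y)=1$, where the sum runs over the $n_v+1\ge3$ additive fibers. So some $b_y\ne1/2$, and $j$ is identically $0$ or $1728$. Thus $N_v\equiv B_v$, and Lemma \ref{lem:variance} applies. The heights vanish because $C_v=\PP^1$. The other terms vanish because $E$ is the complement of a single point. Hence $\nu(N_v)=0$.

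\emph{Constant components.} Suppose that $X_v$ is defined over $k$. Given $t\in T$, choose $I\subset k$ general with $|I|\ge n_v$. At $t$, both $(Y_v,N_v)$ and the constant model are adapted for $F_I$. By Lemma \ref{lem:model}, $\EE$ is trivial.

\emph{Essential components.} Choose $I\subset k$ general with $|I|=n_v+3$. On the generic fiber write
$$\tfrac1r\dv F_I=B_v+\tfrac1r\sum_{i\in I}j^*(i)=\sum_{l=1}^ma_lx_l$$
with distinct points $x_l$. Since $\deg j\le12n_v<r$, we have $0<a_l<1$. If $C_v=\PP^1$, then $2\le n_v\le m-2$. Here the upper bound follows from $m\ge|I|$ when $j$ is nonconstant, and from essentiality when $j$ is constant.

Let $Y'\to T$ be the stable model of $(C_v,x_1,\dots,x_m)$. After a base change that makes the vertical multiplicities of $F_I$ divisible by $r$, we can extend $L_v$ to a Weil divisor $N'$ on $Y'$ for which $F_I$ has no vertical zeros. This model is adapted everywhere, and $N'\equiv\sum a_lx_l$. Put $\EE'=\pi_*\omega(N')$, the dual of $R^1\pi_*\cO(-N')$. Lemmas \ref{lem:model} and \ref{lem:variance} give
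$$\nu(N_v)=\deg\EE\ge\deg\EE'\ge\nu(N')\ge0.$$

Suppose that $\nu(N_v)=0$. We first show that $(C_v,x_1,\dots,x_m)$ is defined over $k$.

If $g(C_v)\ge1$, all the heights $-Z_E^2$ vanish. Comparing two subsets that differ in one element, we see that each $x_l-x_{l'}$ has height zero in the constant Jacobian, so it is a $k$-point. In genus at least $2$, the difference map has finite fibers away from the diagonal, so the $x_l$ are $k$-points. In genus $1$ this holds after a translation.

If $C_v=\PP^1$, then each side of a node $z$ in a fiber of $Y'$ contains at least two marked points. Since $2\le n_v\le m-2$, the variable $e_z$ would take at least three values. So there are no nodes, and the map from $T$ to the affine variety $M_{0,m}$ is constant.

If $j$ is nonconstant on $C_v$, then three of its fibers over $k$-points are now defined over $k$, and hence so is $j$. If instead $j\in k(T)\setminus k$, then $F_I$ vanishes along the fiber of $Y_v$ over any point $t$ with $j(t)\in I$. By Lemma \ref{lem:model} this gives $\deg\EE>\deg\EE'$, a contradiction. So in every case $(C_v,j,B_v)$ is defined over $k$, and therefore so is $X_v$.
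\end{proof}

\subsection{Gluing the components}

\begin{proof}[Proof of Theorem \ref{thm:fibers}]
We use the criterion \eqref{eq:contracted}. By (J1) and the Torelli theorem for curves, $\lambda_1\cdot T=0$ if and only if every $C_v$ is defined over $k$. This also follows from (a), since components over curves of positive genus are essential. So we may assume that it holds.

For a free node $e$ of the generic fiber, let $12\ell_e\ge0$ be the degree of its $j$-invariant as a map $T\to\PP^1$. Apply $R\pi_*$ to the normalization sequence of $L^{-1}$. The other nodes contribute nothing, because their stabilizers act nontrivially on $L$. We get
$$\lambda_2\cdot T=\sum_v\nu(N_v)+\sum_{e\text{ free}}\ell_e=\sum_v\Big(\nu(N_v)+\frac12\sum_{y\in C_v\text{ free}}\ell_y\Big),$$
where $\ell_y=\ell_e$ for a branch $y$ of $e$.

Suppose that $n_v\ge1$. By Proposition \ref{prop:component}, the term indexed by $v$ is nonnegative. It vanishes exactly when (a) holds for $X_v$ and (b) holds for its gluing fibers.

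Suppose that $n_v=0$. Then all $s_v$ branches on $C_v$ are free, and $j$ is a function on $T$, say of degree $12\ell$. So $N_v$ is numerically $\ell$ times a fiber, and by \eqref{eq:RR} the term equals
$$\big(g(C_v)-1+s_v/2\big)\ell.$$
We have $s_v\ge1$ because $n\ge1$, and $s_v\ge3$ in genus $0$ by stability. So the term is nonnegative, and it vanishes exactly when $j\in k$. In that case $X_v$ is defined over $k$.

Summing over $v$ proves the theorem.
\end{proof}

\section{Base curve of genus 0}\label{sec:genus0}

Let $g=0$ and $n\ge2$. Then $\lambda_1=0$, so $\lambda_2$ itself is semiample over $\Z[1/6]$. The group $G$ is trivial, and our sections become classical invariants. Let $t$ be a coordinate on $\PP^1$ and write $F_I=f_0\prod(t-x_i)$. In the basis $t^idt$, $0\le i\le n-2$, of $H^0(\omega\otimes L)$, the section $\Phi/\Psi$ of $\lambda_2^r$ is
$$\pm f_0^{\,n-1}\prod_{k=1}^r\ \prod_{\{x,x'\}\subset E_k}(x-x').$$
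The symmetric functions in the squares of these expressions play the role of theta constants.

We finish with an example over $\CC$. For $2\le d\le6n$ with $\gcd(d,6)>1$, let $\Delta_d$ be the locus of twisted stable maps with two components, on which $j$ has degrees $d$ and $12n-d$.

Place the node at $t=\infty$. The first component is given by coprime polynomials $c_4,c_6$ with $\max(3\deg c_4,2\deg c_6)=d$. It has height $\lceil d/12\rceil$ and depends on $\lfloor d/3\rfloor+\lfloor d/2\rfloor-1$ moduli. The $j$-invariants at the node agree automatically unless $6\mid d$, when this is one condition. In all cases $\dim\Delta_d=10n-3$. These maps are unobstructed, because the tangent bundle of $\overline{\mathcal M}_{1,1}$ pulls back to $L^{10}$ and $H^1(L^{10})=0$. So $\Delta_d$ is a divisor in the $(10n-2)$-dimensional variety $\Mb_\CC$.

By Theorem \ref{thm:fibers}, $\varphi$ is birational, and these divisors behave as follows.
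\begin{itemize}
\item For $d=2$, the first component has no moduli. The image of $\Delta_2$ is the divisor of surfaces with a cuspidal fiber.
\item For $3\le d\le12$, the first component is inessential and has moduli even when the gluing fiber is fixed. So $\Delta_d$ is contracted.
\item For $d>12$, both components are essential. Together with the $j$-invariant of the gluing fiber, they determine the stable map up to finitely many choices. So $\Delta_d$ is not contracted.
\end{itemize}
There are $4n-8$ values of $d$ in the last range. For $n=2$ there are none, in agreement with the one-dimensional boundary of the classical compactification for K3 surfaces. For $n\ge3$, the space $M^*_\CC$ has at least $4n-8$ boundary divisors. The general point of each records two surfaces of positive geometric genus.

\end{document}
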